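\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{\bf Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\pr}{\operatorname{\mathbb P}}
\newcommand{\mean}{\operatorname{\mathbb E}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gnk}{G_{n,k}}

\title{Spanning trees and other spanning subgraphs\\ in uniform attachment graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We investigate which spanning subgraphs occur in the uniform attachment graph $\gnk$, where every new vertex is joined to $k$ random earlier vertices. A constant $k$ is known to suffice for a perfect matching and for a Hamilton cycle. We prove that a constant $k=k(\Delta)$ suffices for any prescribed spanning tree of maximum degree $\Delta$. More generally, a constant suffices for any prescribed spanning graph of bounded degree and growing girth that satisfies a first moment condition at edge probability $O(1/n)$. The same holds for $k$-out graphs and for random regular graphs of constant degree, and for the latter our conditions are also necessary. The proofs rest on two comparisons: $\gnk$ can be coupled to contain a random regular digraph, and inside such a digraph one cannot detect which sparse structure has been planted.
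\end{abstract}

\section{Introduction}

The \emph{uniform attachment graph} $\gnk$ has vertex set $\{1,\dots,n\}$. Each vertex $w\ge2$ is joined to $k$ vertices drawn independently and uniformly from $\{1,\dots,w-1\}$, and repeated edges are merged. We keep $k$ fixed and ask which graphs on $n$ vertices are likely to be subgraphs of $\gnk$.

The model appears in the work of Bollob\'as, Riordan, Spencer and Tusn\'ady~\cite{BRST}. Its spanning subgraphs were first studied by Frieze, P\'erez-Gim\'enez, Pra\l{}at and Reiniger~\cite{FGPR}, who found a perfect matching for $k\ge159$ and a Hamilton cycle for $k\ge3214$, with high probability (whp). Acan~\cite{Acan} lowered these values to $5$ and $13$, and raised the question of how the model compares with the $k$-out and preferential attachment models. Both papers rely on augmenting paths and P\'osa rotations, which are particular to matchings and cycles.

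For the binomial random graph $G(n,p)$ there is a general theory. Montgomery~\cite{Mont} proved that $p=C(\Delta)\log n/n$ suffices for all spanning trees of maximum degree $\Delta$; see~\cite{CLZ} for recent work in this direction. Frankston, Kahn, Narayanan and Park~\cite{FKNP} showed that any family of graphs carrying an $O(1/n)$-spread probability measure has threshold $O(\log n/n)$. The logarithm cannot be removed, because of isolated vertices. It is natural to hope that it disappears in models with no isolated vertices.

For models of constant average degree this has been confirmed one structure at a time. Hamilton cycles were found in random regular graphs by Robinson and Wormald~\cite{RW}, in the $3$-out graph by Bohman and Frieze~\cite{BF}, and in all strong enough expanders by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}. Kahn, Lubetzky and Wormald~\cite{KLW} treated factors into cycles of equal length in random cubic graphs, and Diskin, Hoshen and Zhukovskii~\cite{DHZ} treated factors into copies of a fixed tree in random regular graphs. Alon, Krivelevich and Sudakov~\cite{AKS} embedded almost spanning trees of bounded degree in constant-degree expanders and asked about spanning trees. Pavez-Sign\'e~\cite{PS} handled trees with linearly many leaves. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} handled all bounded-degree trees, but their expanders have degree at least polylogarithmic in $n$. To our knowledge, it was not known that an arbitrary prescribed spanning tree of bounded degree occurs in a random regular graph of constant degree, in a $k$-out graph, or in $\gnk$.

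In this paper we prove this for all three models. It is a case of a general statement: for structures of bounded degree and growing girth, the theorem of~\cite{FKNP} holds in these models without the logarithm. For random regular graphs the statement has a converse, so it characterizes the graphs that occur whp at some constant degree. We also address Acan's question by showing that $\gnk$, although its vertices are far from symmetric, contains a random regular digraph of degree proportional to $k$.

The results are stated in Section~\ref{sec:results}. In Section~\ref{sec:coupling} we find the regular digraph inside $\gnk$, using McDiarmid's replacement method~\cite{McD}. Section~\ref{sec:planting} is the core of the paper. It combines a second moment calculation with Barvinok's idea~\cite{Barv} that a polynomial with no zeros in a large disc is almost determined by its first few coefficients. The main theorems are deduced in Section~\ref{sec:spanning}.

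\section{Main results}\label{sec:results}

\textbf{Notation and terminology.} A sequence of events holds \emph{whp} if its probability tends to $1$ as $n\to\infty$. We write $[n]=\{1,\dots,n\}$ and $(n)_v=n(n-1)\cdots(n-v+1)$, and we often use $(n)_v\ge(n/e)^v$ for $v\le n$. For a set $F$ of edges or arcs, $|F|$ is its size and $v(F)$ is the number of vertices it meets. Forests have infinite girth. In the \emph{$k$-out graph}, each vertex of $[n]$ is joined to $k$ independent uniform elements of $[n]$, and loops are discarded.

A random graph $H$ on $[n]$ is \emph{$C$-spread} if
\[
\pr(F\subseteq H)\le (C/n)^{|F|}\qquad\text{for every set $F$ of edges.}
\]
A \emph{random copy} of $H$ is its image under an independent uniform permutation of $[n]$. For a deterministic $H$, the random copy is $C$-spread exactly when every $F\subseteq H$ has at least as many copies in $G(n,C/n)$, in expectation, as it has in $H$. This is the first moment condition studied in~\cite{MNSZ}.

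The \emph{random regular digraph} $D_{n,d}$ is defined as follows. Give each vertex $d$ out-points and $d$ in-points. A \emph{pairing} is a bijection from the out-points to the in-points. Choose one uniformly, and regard each pair as an arc. Thus $D_{n,1}$ is a uniform permutation. A graph \emph{contains} a digraph on the same vertex set if the ends of every arc are equal or adjacent.

\begin{theorem}\label{thm:trees}
For every $\Delta\ge2$ there is a constant $k=\Delta^{O(1)}$ with the following property. If $T_n$ is a tree with $n$ vertices and maximum degree at most $\Delta$, then whp $\gnk$ contains a copy of $T_n$.
\end{theorem}

\begin{theorem}\label{thm:main}
For all $\Delta\ge2$ and $C\ge3$ there is a constant $k_0=(C\Delta)^{O(1)}$ with the following property. Let $g=g(n)\to\infty$, and let $H$ be a $C$-spread random graph on $[n]$ that always has maximum degree at most $\Delta$ and girth greater than $g$. Then, for $k\ge k_0$, a random copy of $H$ can be coupled with $\gnk$ so that whp it is a subgraph of $\gnk$. The same is true for the $k$-out graph.
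\end{theorem}

\begin{theorem}\label{thm:regular}
Let $H_n$ be a graph with $n$ vertices. The following are equivalent.
\begin{enumerate}
\item[(i)] For some fixed even $r\ge4$, whp the uniformly random $r$-regular graph on $[n]$ contains a copy of $H_n$.
\item[(ii)] The same holds for every sufficiently large fixed $r$, as $n\to\infty$ with $rn$ even.
\item[(iii)] The maximum degree of $H_n$ is bounded, its girth tends to infinity, and there is a constant $C$ such that a random copy of $H_n$ is $C$-spread for all large $n$.
\end{enumerate}
\end{theorem}

Here are some concrete cases.

\begin{corollary}\label{cor:examples}
Fix $\Delta\ge2$ and $\varepsilon>0$. Let $H_n$ have $n$ vertices and maximum degree at most $\Delta$, and let it be one of the following:
\begin{enumerate}
\item[(a)] a forest;
\item[(b)] a disjoint union of cycles of lengths at least $\varepsilon\log n$;
\item[(c)] a subdivision of any graph in which each edge becomes a path of length at least $\varepsilon\log n$.
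\end{enumerate}
For every fixed $k\ge k_0(\Delta,\varepsilon)$, whp each of $\gnk$, the $k$-out graph and the random $k$-regular graph \textup{(}with $kn$ even\textup{)} contains a copy of $H_n$.
\end{corollary}

The link between the models is the next theorem.

\begin{theorem}\label{thm:coupling}
For every fixed $d\ge1$, the graph $G_{n,40d}$ can be coupled with $D_{n,d}$ so that whp it contains $D_{n,d}$. The same is true for the $20d$-out graph.
\end{theorem}

\begin{Remark}
In Theorem~\ref{thm:trees}, $k$ has to grow with $\Delta$. Indeed, a tree can have about $n/\Delta$ vertices of degree $\Delta$, while the degree distribution of $\gnk$ has a geometric tail~\cite{BRST}. We have not optimized the constants, and for perfect matchings and Hamilton cycles those of~\cite{Acan} are much smaller. Our tree is prescribed in advance; we do not prove that one sample of $\gnk$ contains all trees of maximum degree $\Delta$ at once. We also do not treat preferential attachment.
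\end{Remark}

\section{Regular digraphs inside $\gnk$}\label{sec:coupling}

We begin with a robust form of Walkup's theorem~\cite{Walkup}, which is used again in Section~\ref{sec:spanning}.

\begin{lemma}\label{lem:hall}
Consider a random bipartite multigraph with two sides of size $m\to\infty$, in which each vertex has $10$ designated edges. Suppose that either
\begin{enumerate}
\item[(a)] the designated edges of all vertices lead to independent uniform vertices on the other side, or
\item[(b)] the graph is the union of $10$ independent uniform perfect matchings, and each edge is designated at both ends.
\end{enumerate}
Then whp a perfect matching survives every deletion of edges in which each vertex loses at most one of its designated edges.
\end{lemma}

\begin{proof}
Suppose no perfect matching survives. By Hall's theorem there are sets $S$ and $U$ on opposite sides, with $|U|=|S|-1$, such that all remaining edges from $S$ end in $U$. The complements of $U$ and $S$ form another such pair, so we may assume $|U|\le m/2$. Each vertex of $S$ has at least $9$ designated edges ending in $U$; in particular $u:=|U|\ge1$. In both models, $j$ given designated edges of $S$ all end in $U$ with probability at most $(u/m)^j$. So the probability of failure is at most
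\[
2\sum_{1\le u\le m/2}\binom m{u+1}\binom mu\big(10(u/m)^9\big)^{u+1}
\le2\sum_{1\le u\le m/2}\big(10e^2(u/m)^7\big)^{u+1}.
\]
As $10e^2/2^7<0.6$, the sum tends to $0$ by dominated convergence.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:coupling}}]
Put $N=dn$. Let every point make $10$ independent uniform choices among the $N$ points of the opposite kind. By Lemma~\ref{lem:hall}(a), whp the resulting bipartite graph $\Gamma$ contains a pairing. Given that it does, a uniformly chosen pairing in $\Gamma$ is a uniform pairing, by symmetry. The $2d$ points of a vertex together choose $20d$ independent uniform vertices. This proves the statement for the $20d$-out graph. It also shows that, uniformly over all families $\mathcal F$ of pairings,
\begin{equation}\label{eq:family}
\pr(\Gamma\text{ contains a member of }\mathcal F)\ge|\mathcal F|/N!-o(1).
\end{equation}

Suppose now that each point $p$, at vertex $w$ say, has a \emph{list} $L(p)\subseteq[w-1]$. Call a pairing \emph{allowed} if $v\in L(p)$ whenever $p$ is paired with a point at an older vertex $v<w$.

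\begin{claim}
There are independent random lists, coupled with $\Gamma$, such that every pairing in $\Gamma$ is allowed and
\begin{equation}\label{eq:miss}
\pr(L(p)\cap S=\emptyset)\ge\Big(1-\frac{|S|}{w-1}\Big)^{20}
\end{equation}
for every point $p$ at a vertex $w\ge2$ and every $S\subseteq[w-1]$.
\end{claim}

\begin{proof}[Proof of the claim]
Number the points of each kind from $1$ to $N$ in the order of their vertices. We generate each choice of a point $p'$ at vertex $v$ as follows, independently of all other choices. For every opposite point $p$ with number $s>dv$, toss a coin with success probability $1/s$, and on success put $v$ in $L(p)$. Also, if $v\ge2$, put a uniform $u\in[v-1]$ in $L(p')$.

If some coin succeeds, $p'$ chooses the successful point with the largest number. A given $s$ is chosen with probability $\frac1s\prod_{s<s'\le N}(1-\frac1{s'})=\frac1N$. With the remaining probability $dv/N$ no coin succeeds. In that case $p'$ chooses a uniform opposite point at $v$ with probability $1/v$, and a uniform opposite point at $u$ otherwise. So the choice is uniform on all $N$ points, and every pairing made of chosen pairs is allowed.

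Different lists depend on different random variables, so they are independent. Let $p$ have number $s$ and lie at $w$, so that $s>d(w-1)$. Its list consists of $10$ uniform elements of $[w-1]$, together with the vertices $v<w$ for which one of $10d$ coins has succeeded. With $x=|S|/(w-1)$, Bernoulli's inequality gives
\[
\pr(L(p)\cap S=\emptyset)=(1-x)^{10}(1-1/s)^{10d|S|}\ge(1-x)^{20}.\qedhere
\]
\end{proof}

Fix $\mathcal F$ and a point $p$, and condition on all lists except $L(p)$. A pairing uses $p$ once. Hence the event that some member of $\mathcal F$ is allowed is either certain or has the form $\{L(p)\cap S\ne\emptyset\}$ for a determined, possibly empty, set $S$. By~\eqref{eq:miss}, its probability does not decrease if we replace $L(p)$ by $20$ independent uniform elements of $[w-1]$. Make this replacement at one point after another. At the end, the lists of the $2d$ points at $w$ form $40d$ independent uniform choices from $[w-1]$. Together with~\eqref{eq:family}, this yields
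\[
\pr(G_{n,40d}\text{ contains the digraph of a member of }\mathcal F)\ge|\mathcal F|/N!-o(1),
\]
uniformly in $\mathcal F$.

We finish with Strassen's theorem~\cite{Strassen}. Let $\mu,\nu$ be probability measures on finite sets with a relation between them. If $\nu(\text{elements related to some element of }A)\ge\mu(A)-\eta$ for every $A$, then there is a coupling whose two coordinates are related with probability at least $1-\eta$. Applied to pairings and graphs, this gives the required coupling.
\end{proof}

\section{Planted permutations}\label{sec:planting}

A \emph{$q$-tuple} is a sequence $\sigma=(\sigma_1,\dots,\sigma_q)$ of permutations of $[n]$. We identify it with a set of $qn$ colored arcs, the arc $v\to\sigma_c(v)$ having color $c$. Cycles and distances refer to the underlying multigraph, in which loops and pairs of parallel edges are cycles of length $1$ and $2$. A random $q$-tuple is \emph{$C$-spread} if $\pr(F\subseteq\sigma)\le(C/n)^{|F|}$ for every set $F$ of colored arcs. It is \emph{exchangeable} if its law is invariant under relabeling the vertices. The \emph{uniform} $q$-tuple, made of independent uniform permutations, is exchangeable and $3$-spread.

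Given $d$, let $\sigma^+$ be the sequence of $q$ multidigraphs obtained by adding an independent copy of $D_{n,d-1}$ to each $\sigma_c$, without recording which arcs came from $\sigma_c$. This section is devoted to showing that $\sigma^+$ forgets the law of $\sigma$.

\begin{theorem}\label{thm:forget}
Fix $q\ge1$, $C\ge3$ and an integer $d\ge(8qC)^8$, and let $g=g(n)\to\infty$. Let $\sigma$ and $\tau$ be exchangeable $C$-spread random $q$-tuples that always have girth greater than $g$. Then the total variation distance between $\sigma^+$ and $\tau^+$ tends to $0$.
\end{theorem}

Throughout the section $n$ is large, and we put
\[
K=2C,\qquad B=4qK,\qquad R=B^4,\qquad h_0=\Big\lfloor\frac{\log n}{2\log B}\Big\rfloor.
\]
Thus $d\ge B^8$, $B^{h_0}\le\sqrt n$ and $R^{h_0+1}\ge n^2$.

\subsection*{The second moment}

Let $N=dn$. A \emph{lift} of a permutation $\alpha$ is a choice, for each $v$, of a pair consisting of an out-point of $v$ and an in-point of $\alpha(v)$. There are $d^{2n}$ lifts. Choose one uniformly and extend it uniformly to a pairing. The resulting digraph is distributed as $\alpha$ plus $D_{n,d-1}$. With respect to the uniform pairing, this random pairing has density
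\[
L_\alpha(\omega)=\frac{N!}{d^{2n}(N-n)!}\cdot\#\{\text{lifts of $\alpha$ contained in }\omega\}.
\]
So, for a random $q$-tuple $\sigma$, the digraphs $\sigma^+$ arise from $q$ pairings with joint density
\[
f_\sigma(\omega_1,\dots,\omega_q)=\mean\prod_{c=1}^qL_{\sigma_c}(\omega_c).
\]
Inner products and norms below are taken with respect to uniform pairings. Our aim is to show that $\langle f_\sigma,f_\tau\rangle$ is asymptotically the same for all $\sigma,\tau$ as in the theorem.

For a set $F$ of colored arcs, let $\inj(F,\tau)$ count the injections of its vertex set into $[n]$ that send each arc to an arc of $\tau$ with the same color. If $\tau$ is exchangeable, then
\begin{equation}\label{eq:exch}
\pr(F\subseteq\tau)=\mean\inj(F,\tau)/(n)_{v(F)}.
\end{equation}
For $y=(y_1,\dots,y_q)$, let $y^F$ be the product over the arcs of $F$ of $y_c$, where $c$ is the color of the arc.

Let $X,Y_1,\dots,Y_q$ be independent of each other and of the tuples. Here $X$ has the Gamma distribution with shape $n+1$ and scale $1$, and each $(d-1)^2Y_c$ has the Gamma distribution with shape $N-2n+1$ and scale $1$. Define
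\[
Z(\sigma,\tau)=\sum_{F\subseteq\sigma}\inj(F,\tau)\,Y^FX^{-v(F)},\qquad
\kappa=\frac{N!\,(N-2n)!}{(N-n)!^2}\Big(\frac{d-1}d\Big)^{2n}.
\]

\begin{lemma}\label{lem:kernel}
If $\sigma$ and $\tau$ are independent random $q$-tuples and $\tau$ is exchangeable, then
\[
\langle f_\sigma,f_\tau\rangle=\kappa^q\mean Z(\sigma,\tau).
\]
Moreover $\kappa\le1$, and $\langle f_\sigma,f_\tau\rangle\le2^q$ when both tuples are uniform.
\end{lemma}

\begin{proof}
Let the permutations $\alpha$ and $\alpha'$ have $j$ arcs in common. A lift of $\alpha$ and a lift of $\alpha'$ fit in one pairing exactly when they share some number $i$ of pairs and no other points. There are $\binom jid^{2i}(d(d-1))^{2(n-i)}$ such choices of two lifts. Each lies in a uniform pairing with probability $(N-2n+i)!/N!$. Therefore
\begin{equation}\label{eq:kernel}
\langle L_\alpha,L_{\alpha'}\rangle=\kappa\sum_i\binom ji\frac{(N-2n+i)!}{(N-2n)!\,(d-1)^{2i}}=\kappa\mean(1+Y_1)^j.
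\end{equation}
Multiplying over the colors, we get $\langle f_\sigma,f_\tau\rangle=\kappa^q\mean\sum_{F\subseteq\sigma\cap\tau}Y^F$. The first assertion follows from~\eqref{eq:exch} and $\mean X^{-v}=1/(n)_v$.

The rest is the familiar second moment for perfect matchings in regular bipartite graphs~\cite{BM}. Let $\beta=1-(d-1)^{-2}$. Stirling's formula gives $\kappa\sim\beta^{(d-2)n+1/2}$, so $\kappa\le1$. For independent uniform permutations, $\mean(1+y)^j=\sum_{i\le n}y^i/i!\le e^y$. So the average of~\eqref{eq:kernel} is at most
\[
\kappa\mean e^{Y_1}=\kappa\beta^{-(d-2)n-1}\longrightarrow\beta^{-1/2}<2.\qedhere
\]
\end{proof}

Let $\mathcal G$ be the event that $X\ge n/2$ and $Y_c\le4n/d$ for all $c$.

\begin{lemma}\label{lem:tail}
If $\sigma$ and $\tau$ are independent and $\tau$ is exchangeable and $K$-spread, then $\mean[Z(\sigma,\tau)\ind_{\mathcal G^c}]\to0$.
\end{lemma}

\begin{proof}
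For fixed $y_1,\dots,y_q\ge0$, equation~\eqref{eq:exch} gives
\begin{equation}\label{eq:crude}
\mean\sum_{F\subseteq\sigma}y^F\,\frac{\inj(F,\tau)}{(n)_{v(F)}}\le\prod_c\Big(1+\frac{Ky_c}n\Big)^n\le e^{K\sum_cy_c}.
\end{equation}
For $0\le\theta\le2d$ we have $\mean e^{\theta Y_c}=(1-\theta/(d-1)^2)^{-(N-2n+1)}\le e^{3\theta n/d}$. Hence the contribution of $\{Y_1>4n/d\}$ is at most
\[
\mean\big[e^{dY_1-4n}e^{K\sum_cY_c}\big]\le e^{-n+3qKn/d},
\]
and likewise for the other colors. Next, for $v\le n$,
\[
\mean\big[X^{-v}\ind_{X<n/2}\big]\le\mean\big[X^{-v}e^{n/2-X}\big]=\frac{e^{n/2}\,2^{v-n-1}}{(n)_v}\le\frac{e^{-n/6}\,2^v}{(n)_v}.
\]
Since $2^{v(F)}\le4^{|F|}$, we can apply~\eqref{eq:crude} with $y=4Y$. The contribution of $\{X<n/2\}$ is then at most $e^{-n/6+12qKn/d}$. All of these bounds tend to $0$.
\end{proof}

\subsection*{The contribution of forests}

Let $b_h(\sigma)$ be the number of arcs of $\sigma$ that lie on cycles of length at most $h$, and let
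\[
\Lambda(\sigma)=\sum_{h=1}^{h_0}b_h(\sigma)R^{-h}.
\]
For a $K$-spread tuple, counting cycles with a marked arc gives
\begin{equation}\label{eq:cycles}
\mean b_h(\sigma)\le\sum_{\ell=1}^h(2qn)^\ell(K/n)^\ell\le B^h.
\end{equation}
A \emph{switch} replaces two arcs $u\to u'$ and $w\to w'$ of one color by the arcs $u\to w'$ and $w\to u'$ of that color. The following argument is in the style of Erd\H os and Sachs~\cite{ES}.

\begin{lemma}\label{lem:switch}
If $h\le h_0$ and $b_h(\sigma)<n/2$, then at most $b_h(\sigma)$ switches turn $\sigma$ into a tuple of girth greater than $h$.
\end{lemma}

\begin{proof}
Call a cycle short if its length is at most $h$, and let $u\to u'$ lie on a short cycle. At most $4(2q)^h\le4\sqrt n$ vertices are within distance $h$ of $\{u,u'\}$. So there is an arc $w\to w'$ of the same color that lies on no short cycle and has both ends at distance more than $h$ from $\{u,u'\}$. Switch these two arcs.

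A short cycle through exactly one new arc would give a path of length less than $h$ between $\{u,u'\}$ and $\{w,w'\}$. A short cycle through both would give either such a path or a path from $w$ to $w'$ that closes a short cycle with the old arc $w\to w'$. Neither is possible. Thus no short cycle is created, and $b_h$ decreases.
\end{proof}

By~\eqref{eq:cycles} for the uniform tuple, together with Lemma~\ref{lem:switch}, tuples of girth greater than $h_0$ exist.

Let $Z^\circ(\sigma,\tau)$ be the part of the sum $Z(\sigma,\tau)$ in which $F$ is a forest, the empty forest included. Although $\log Z^\circ$ has order $n$, the next lemma determines it up to an additive error that depends only on short cycles.

\begin{lemma}\label{lem:forest}
There is a function $\Phi=\Phi_n(X,Y)$ such that, on $\mathcal G$, all $q$-tuples $\sigma$ and $\tau$ satisfy
\[
|\log Z^\circ(\sigma,\tau)-\Phi|\le8\Lambda(\sigma)+8\Lambda(\tau)+2/n.
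\]
\end{lemma}

\begin{proof}
Fix $X$ and $Y$ satisfying $\mathcal G$. Regard $\sigma$ and $\tau$ as living on disjoint copies of $[n]$, and call these $2n$ vertices \emph{sites}. A \emph{piece} $\gamma$ consists of a tree $A\subseteq\sigma$ with $\ell(\gamma)\ge1$ arcs and an injection counted by $\inj(A,\tau)$. It occupies $2\ell(\gamma)+2$ sites, namely the vertices of $A$ and their images. Its weight is $w(\gamma)=Y^AX^{-\ell(\gamma)-1}$. For a set $S$ of sites and $\lambda\in\mathbb C$, let
\[
P_S(\lambda)=\sum_{\mathcal A}\ \prod_{\gamma\in\mathcal A}w(\gamma)\lambda^{\ell(\gamma)},
\]
where $\mathcal A$ ranges over collections of pieces occupying disjoint subsets of $S$. Write $P$ for this polynomial when $S$ consists of all sites. Then $P(1)=Z^\circ(\sigma,\tau)$.

The first claim is the usual induction for polymer models~\cite{GK}.

\begin{claim}[1]
For $|\lambda|\le R$, no $P_S(\lambda)$ vanishes, and $|P_S(\lambda)/P_{S\setminus\{x\}}(\lambda)-1|\le1/2$ for all $x\in S$.
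\end{claim}

\begin{proof}[Proof of the claim]
A tree with $\ell$ arcs through a given site is traced by a closed walk of length $2\ell$, so there are at most $(2q)^{2\ell}$ such trees. A piece is determined by this tree and the site corresponding to the given one in the other copy. Hence at most $n(4q^2)^\ell$ pieces with $\ell$ arcs occupy a given site. Each has weight at most $(4n/d)^\ell(2/n)^{\ell+1}$.

Use induction on $|S|$, starting from $P_\emptyset=1$. We have
\[
P_S=P_{S\setminus\{x\}}+\sum_{\gamma}w(\gamma)\lambda^{\ell(\gamma)}P_{S\setminus\gamma},
\]
where the sum is over pieces inside $S$ that occupy $x$. Removing sites one at a time, the induction hypothesis gives $|P_{S\setminus\gamma}/P_{S\setminus\{x\}}|\le2^{2\ell(\gamma)+1}$. Therefore
\[
\Big|\frac{P_S}{P_{S\setminus\{x\}}}-1\Big|\le4\sum_{\ell\ge1}\Big(\frac{128q^2R}d\Big)^\ell\le\frac12,
\]
because $d\ge B^4R\ge1152q^2R$.
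\end{proof}

So each $\log P_S$, normalized to vanish at $0$, is analytic on the disc $|\lambda|\le R$. Removing one site changes it there by at most $\log2<1$. Write
\[
\log P(\lambda)=\sum_{h\ge1}a_h(\sigma,\tau)\lambda^h.
\]
Removing the $n$ sites of $\sigma$ leaves the polynomial $1$, so Cauchy's estimate gives
\begin{equation}\label{eq:coef}
|a_h(\sigma,\tau)|\le nR^{-h}.
\end{equation}
If we make a switch in $\sigma$ or $\tau$ and remove the at most four sites involved, the old and new polynomials become equal. By Cauchy's estimate again,
\begin{equation}\label{eq:lip}
\text{a switch changes $a_h(\sigma,\tau)$ by at most $8R^{-h}$.}
\end{equation}

\begin{claim}[2]
For $h\le h_0$, the coefficient $a_h(\sigma,\tau)$ takes the same value $u_h$ for all pairs of tuples of girth greater than $h$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\tau$ have girth greater than $h$, and let $F$ be any connected colored multidigraph with at most $h$ arcs. We count all maps, injective or not, that send the arcs of $F$ to arcs of $\tau$ of the same color. The image of one vertex can be chosen in $n$ ways, and it determines the map uniquely along a spanning tree. Each further arc closes a cycle of $F$, which spells a word of length at most $h$ in the $\tau_c^{\pm1}$. The arc is respected exactly when this word fixes a certain vertex. If the word reduces to the empty word, this always happens. Otherwise it never happens, since it would produce a cycle of length at most $h$ in $\tau$. So the count is $n$ or $0$, and which of the two does not depend on $\tau$.

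For disconnected $F$ the counts multiply. By M\"obius inversion over the partitions of the vertex set, $\inj(F,\tau)$ is therefore independent of $\tau$ for every $F$ with at most $h$ arcs. The coefficient of $\lambda^\ell$ in $P$ is
\[
\sum_F\frac{\inj(F,\sigma)\inj(F,\tau)}{|\mathrm{Aut}(F)|}\,Y^FX^{-v(F)},
\]
summed over the isomorphism types of colored directed forests with $\ell$ arcs and no isolated vertices. For $\ell\le h$ this does not depend on $\sigma$ or $\tau$, and these coefficients determine $a_h$.
\end{proof}

For arbitrary $\sigma,\tau$ and $h\le h_0$ we now have
\[
|a_h(\sigma,\tau)-u_h|\le8\big(b_h(\sigma)+b_h(\tau)\big)R^{-h}.
\]
If both values of $b_h$ are below $n/2$, this follows from Lemma~\ref{lem:switch} and~\eqref{eq:lip}. Otherwise it follows from~\eqref{eq:coef}. Put $\Phi=\sum_{h\le h_0}u_h$ and sum over $h$. By~\eqref{eq:coef}, the terms with $h>h_0$ contribute at most $2nR^{-h_0-1}\le2/n$.
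\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:forget}}]
Let $I=\kappa^q\mean[e^\Phi\ind_{\mathcal G}]$. We first show that $I$ is bounded. For a uniform tuple, \eqref{eq:cycles} gives $\mean\Lambda\le1$. Apply Lemmas~\ref{lem:kernel} and~\ref{lem:forest} to two independent uniform tuples. Since $Z\ge Z^\circ$, Jensen's inequality gives
\begin{equation}\label{eq:bounded}
2^q\ge Ie^{-16-2/n}.
\end{equation}

Now let $\sigma$ and $\tau$ be as in the theorem, and take them independent. By~\eqref{eq:cycles} and the girth assumption, $\mean\Lambda\le\sum_{h>g}B^{-3h}=o(1/g)$ for each of them. Condition each on the event $\Lambda\le1/g$. This changes their laws by $o(1)$ in total variation, and they remain exchangeable and $K$-spread.

Call a nonempty set of arcs \emph{cyclic} if each of its components contains a cycle, and let
\[
W=\sum_{\text{cyclic }F\subseteq\sigma}\Big(\frac{8n}d\Big)^{|F|}\frac{\inj(F,\tau)}{(n)_{v(F)}}.
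\]
A cyclic $F$ has $v(F)\le|F|$, so on $\mathcal G$ it satisfies $Y^FX^{-v(F)}\le(8n/d)^{|F|}/(n)_{v(F)}$. Split each set of arcs into its tree components and its other components, and drop the requirement that the two parts and their images be disjoint. This shows that, on $\mathcal G$,
\begin{equation}\label{eq:split}
Z^\circ\le Z\le(1+W)Z^\circ.
\end{equation}
The number of sets of $\ell$ colored arcs that meet exactly $v\le\ell$ vertices is at most
\[
\binom nv\binom{qv^2}\ell\le\Big(\frac{en}v\Big)^\ell(eqv)^\ell=(e^2qn)^\ell.
\]
A cyclic subset of $\sigma$ has more than $g$ arcs. So, by~\eqref{eq:exch} and spreadness,
\[
\mean W=\sum_{\text{cyclic }F}\Big(\frac{8n}d\Big)^{|F|}\pr(F\subseteq\sigma)\pr(F\subseteq\tau)
\le\sum_{\ell>g}\ell\Big(\frac{8e^2qK^2}d\Big)^\ell\longrightarrow0.
\]
Combining this with~\eqref{eq:bounded}, \eqref{eq:split} and Lemmas~\ref{lem:kernel}, \ref{lem:tail} and~\ref{lem:forest}, we obtain
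\[
\langle f_\sigma,f_\tau\rangle=(1+o(1))I+o(1)=I+o(1).
\]
The same estimate applies to two independent copies of $\sigma$, and to two of $\tau$. Hence
\[
\|f_\sigma-f_\tau\|_2^2=\langle f_\sigma,f_\sigma\rangle-2\langle f_\sigma,f_\tau\rangle+\langle f_\tau,f_\tau\rangle\longrightarrow0.
\]
The total variation distance between $\sigma^+$ and $\tau^+$ is at most $\|f_\sigma-f_\tau\|_2$.
\end{proof}

\section{Spanning subgraphs}\label{sec:spanning}

We will apply Theorem~\ref{thm:forget} to two tuples. One contains the desired graph $H$, and the other is easy to find in the host graph. Both come from the same construction.

\begin{lemma}\label{lem:complete}
Let $H$ be as in Theorem~\ref{thm:main}, and assume $g\le\log\log n$. Put $q=\Delta+1$ and $C'=2(C+60)$. There is an exchangeable $C'$-spread random $q$-tuple $\sigma^H$, always of girth greater than $g$, which can be coupled with a random copy of $H$ so that whp its underlying graph contains that copy. If $H$ has no edges, then $\sigma^H$ can also be coupled so that whp its arcs lie in the union of $10q$ independent uniform permutations.
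\end{lemma}

\begin{proof}
By Vizing's theorem, $H$ splits into matchings $H_1,\dots,H_q$. Orient the edges arbitrarily. For each $c$, the set of vertices that are not tails in $H_c$ and the set of vertices that are not heads in $H_c$ have the same size $m_c\ge n/2$. Let $\Gamma_c$ be the union of $10$ uniform bijections from the first set to the second, all independent given $H$.

Let $\Omega$ be the union of all the $H_c$ and $\Gamma_c$. Give each matching and each bijection its own color, so that there are $11q$ colors. Given $H$, one of the bijections contains $j$ specified arcs with probability at most $1/(m_c)_j\le(6/n)^j$. So a set $F$ of colored arcs, of which $i$ have the colors of $H$, satisfies
\begin{equation}\label{eq:omega}
\pr(F\subseteq\Omega)\le(C/n)^i(6/n)^{|F|-i}.
\end{equation}
The expected number of sets $F\subseteq\Omega$ with $v(F)<|F|\le2g$ is therefore at most
\[
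\sum_{\ell\le2g}\ell\,n^{\ell-1}(11q\ell^2)^\ell\Big(\frac{C+6}n\Big)^\ell=o(1).
\]
Thus whp the cycles of length at most $g$ in $\Omega$ are pairwise vertex-disjoint. Each of them has an arc outside $H$, because $H$ has girth greater than $g$. Delete one such arc from each. Every vertex meets at most one deleted arc, so by Lemma~\ref{lem:hall}(b), whp what remains of each $\Gamma_c$ still contains a bijection between its two sets. Adding this bijection to $H_c$ gives a permutation $\sigma_c$, and $(\sigma_1,\dots,\sigma_q)$ has girth greater than $g$.

Condition on the success of this construction, and relabel everything by an independent uniform permutation. Let $\sigma^H$ be the resulting tuple, which is exchangeable. An arc of $\sigma_c$ comes from $H_c$ or from one of $10$ bijections, and the conditioning at most doubles probabilities. So~\eqref{eq:omega} shows that $\sigma^H$ is $C'$-spread. The conditioning changes laws by $o(1)$ in total variation, which gives the first coupling. If $H$ has no edges, the relabeled bijections are $10q$ independent uniform permutations before the conditioning, which gives the second.
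\end{proof}

\begin{lemma}\label{lem:host}
Let $H$ be as in Theorem~\ref{thm:main}, let $q$ and $C'$ be as above, and let $d=\lceil(8qC')^8\rceil$. Let $\mathcal D$ be the union of $10q$ copies of $D_{n,1}$ and $q$ copies of $D_{n,d-1}$, all independent. Then a random copy of $H$ can be coupled with $\mathcal D$ so that whp it lies in the underlying graph of $\mathcal D$.
\end{lemma}

\begin{proof}
We may decrease $g$, so assume $g\le\log\log n$. Let $\sigma=\sigma^H$, and let $\tau$ be the tuple that Lemma~\ref{lem:complete} gives for the graph with no edges. We have three couplings, each of which succeeds whp. First, a random copy of $H$ lies in the underlying graph of $\sigma^+$. Second, $\sigma^+=\tau^+$, by Theorem~\ref{thm:forget}. Third, the arcs of $\tau^+$ lie in $\mathcal D$. Composing them proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Take $k_0=40(10q+q(d-1))$, which is $(C\Delta)^{O(1)}$. Split the $k$ choices of each vertex into groups, one for each digraph making up $\mathcal D$. The groups form independent uniform attachment graphs. Applying Theorem~\ref{thm:coupling} to each, we can couple $\gnk$ so that whp it contains $\mathcal D$. Lemma~\ref{lem:host} completes the proof. The argument for the $k$-out graph is the same.
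\end{proof}

For random regular graphs we need some known facts about contiguity. Two sequences of probability spaces are \emph{contiguous} if the same events hold whp in both. Contiguity is preserved by finite products~\cite{Janson}. All degrees below are fixed.
\begin{enumerate}
\item[(F1)] For $r\ge3$, the uniform simple $r$-regular bipartite graph is contiguous to the union of $r$ independent uniform perfect matchings of $K_{n,n}$, conditioned on being disjoint~\cite{MRRW}.
\item[(F2)] For $s\ge2$, the uniform simple $2s$-regular graph is contiguous to the underlying multigraph of $s$ independent uniform permutations, conditioned on being simple~\cite{GJKW}.
\item[(F3)] For $r\ge3$ and even $n$, the uniform simple $(r+1)$-regular graph is contiguous to the union of a uniform simple $r$-regular graph and a uniform perfect matching, conditioned on being disjoint~\cite{Janson,Wormald}.
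\end{enumerate}
Each of these conditioning events has probability bounded away from $0$. The same is true of the event that $D_{n,r}$ has no repeated arc, and given that event, $D_{n,r}$ is a uniform simple $r$-regular bipartite graph between tails and heads (see~\cite{Wormald}).

\begin{proof}[{\bf Proof of Theorem~\ref{thm:regular}}]
Assume (iii), and apply Lemma~\ref{lem:host} to a random copy of $H_n$. Whp the underlying graph of $\mathcal D$ contains a copy of $H_n$. This remains true if we condition each $D_{n,d-1}$ to have no repeated arc. By (F1), it remains true if we then replace each of them by $d-1$ uniform permutations conditioned to be disjoint. We may add further independent permutations, and condition on the whole underlying multigraph being simple. By (F2), we obtain (ii) for every even $r\ge2(10q+q(d-1))$. The odd values of $r$ follow from (F3).

Clearly (ii) implies (i). Assume (i), and let $G$ be the random $r$-regular graph. The maximum degree of $H_n$ is at most $r$. For every fixed $h$, the probability that $G$ has girth greater than $h$ is bounded away from $0$~\cite{Wormald}, so the girth of $H_n$ tends to infinity. In the configuration model, the probability of simplicity is bounded away from $0$. Hence every nonempty set $F$ of at most $rn/2$ edges satisfies
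\[
\pr(F\subseteq G)\le\frac{O(1)\,r^{2|F|}}{(rn-1)(rn-3)\cdots(rn-2|F|+1)}\le(C_r/n)^{|F|}
\]
for a constant $C_r$. Condition on $G$ containing a copy of $H_n$, and choose one of the copies uniformly. By symmetry this is a random copy of $H_n$. For large $n$ it contains $F$ with probability at most $2\pr(F\subseteq G)$, so it is $2C_r$-spread.
\end{proof}

\begin{proof}[{\bf Proofs of Theorem~\ref{thm:trees} and Corollary~\ref{cor:examples}}]
Let $F$ be isomorphic to a subgraph of $H_n$, with $\ell$ edges, $v\le2\ell$ non-isolated vertices and $c$ nontrivial components. Its cycle rank is $\rho=\ell-v+c$. In case (a), $\rho=0$. In case (b), $\rho$ is the number of complete cycles in $F$. In case (c), $\rho$ is at most the number of complete subdivided edges in $F$. So in all cases $\rho\le\ell/(\varepsilon\log n)$, and the girth of $H_n$ is at least $\varepsilon\log n$.

There are at most $n^c\Delta^\ell$ embeddings of $F$ in $H_n$. So a random copy of $H_n$ contains $F$ with probability at most
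\[
\frac{n^c\Delta^\ell}{(n)_v}\le e^v\Delta^\ell n^{\rho-\ell}\le\Big(\frac{\Delta e^{2+1/\varepsilon}}n\Big)^\ell.
\]
Thus the random copy is $\Delta e^{2+1/\varepsilon}$-spread. The corollary follows from Theorem~\ref{thm:main} and the proof of Theorem~\ref{thm:regular}, where the bound on the degree depends only on $\Delta$ and the spread constant. For trees we may take $\varepsilon=1$, and Theorem~\ref{thm:main} gives $k=\Delta^{O(1)}$.
\end{proof}

\end{document}
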